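\documentclass[11pt]{amsart}

\usepackage{times,bbm}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\Chi{\mathbbm{1}}
\def\EE{{\mathbb E}}
\def\eps{\varepsilon}
\def\I{\mathcal I}
\def\Per{{\rm Per}\,}
\def\RR{{\mathbb R}}
\def\SS{{\mathbb S}}

\begin{document}

\title{Polarized translates and the shadows of non-convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Lutwak's inequality for affine quermassintegrals holds without
convexity. Among all Borel sets of given volume in $\RR^d$, ellipsoids minimize
the $L_{-d}$-mean of the volumes of the $k$-dimensional projections, for every
$1\le k<d$. Milman and Yehudayoff proved this for convex bodies and left the
case of compact sets open. We polarize the family of all translates of a set
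with respect to the translation parameter, and then select one member at random.
This preserves the expected volume and does not increase the expected volume of
any shadow. For a suitable sequence of polarizations, an estimate for the
expected drop of an affine invariant functional yields the sharp constant.
As corollaries, we obtain an averaged Loomis--Whitney inequality for arbitrary
sets and a family of sharp inequalities for functions that strengthens the
affine Sobolev inequality.
\end{abstract}
\maketitle

\section{Introduction}

A set of large volume must cast large shadows. The best known statement of this
kind is the Loomis--Whitney inequality~\cite{LW}, which applies to every compact
set but involves only the coordinate projections. Sharp inequalities that involve
all projections belong to the theory of convex bodies. They include the
inequalities of Urysohn, Alexandrov, Blaschke--Santal\'o, and Petty.
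Lutwak~\cite{Lutwak1,Lutwak2} conjectured an affine invariant inequality for
projections of every dimension: if $A\subset\RR^d$ is a convex body and $A^*$ is
a ball of the same volume, then
\begin{equation}\label{eq:Lutwak}
\int m(\pi_FA)^{-d}\,dF\ \le\ \int m(\pi_FA^*)^{-d}\,dF\,.
\end{equation}
Here $F$ is a uniformly distributed $k$-dimensional subspace, $\pi_F$ is the
orthogonal projection onto $F$, and $m$ denotes volume. The conjecture was proved
by Milman and Yehudayoff~\cite{MY}. Both sides of Eq.~\eqref{eq:Lutwak} make sense
for every compact set, and the problem of extending the inequality to such sets
is raised in~\cite[Section 8]{MY}.

In this paper, we solve this problem for all $d$ and $k$. The result does not
follow by taking convex hulls, because the shadows of a set can be much smaller
than those of its hull. Nor does it follow from inequalities for the perimeter,
which count each point of a shadow as often as it is covered.

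The method grows out of the work of Burchard and Fortier on random
polarizations~\cite{BF}. They detect symmetry through the expected drop of a
functional in one random step, and they track the effect of a sequence of
polarizations by a composition of folding maps. We use both devices, but apply
the polarizations in an auxiliary space of high dimension. There the folding maps
are flexible enough to produce the random deformation that
Eq.~\eqref{eq:Lutwak} calls for. The convex case is not used, so the argument also
gives a new proof of the inequality of Milman and Yehudayoff.

\section{Main results}

Fix integers $1\le k<d$. Let $G$ be the Grassmannian of $k$-dimensional subspaces
of $\RR^d$, with its rotation invariant probability measure $dF$. The closed
centered ball of radius $L$ is denoted by $B_L$, and $B=B_1$. On a Euclidean space
of dimension $j$, we write $m$ for Lebesgue measure divided by the volume
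$\omega_j$ of the unit ball. Thus {\em unit balls have volume one in every
dimension}. By the affine invariance proved by Grinberg~\cite{Grinberg}, every
ellipsoid $D\subset\RR^d$ satisfies
\begin{equation}\label{eq:ellipsoid}
\int_G m(\pi_FD)^{-d}\,dF=m(D)^{-k}\,.
\end{equation}

The {\bf shadow} of a Borel set $A\subset\RR^d$ on a subspace $F\in G$ is
$$
A_F=\bigl\{y\in F:\ A\cap(y+F^\perp)\ \mbox{has positive $(d-k)$-dimensional measure}\bigr\}\,.
$$
By Fubini's theorem, $A_F$ is a Borel set, $m(A_F)$ is a Borel function of $F$,
and almost every point of $A$ projects into $A_F$. Since $A_F\subset\pi_FA$,
lower bounds for shadows imply lower bounds for projections.

\begin{thm}[Lutwak's inequality for Borel sets]\label{thm:main}
For every Borel set $A\subset\RR^d$ of positive volume,
\begin{equation}\label{eq:main}
\int_G m(A_F)^{-d}\,dF\ \le\ m(A)^{-k}\,.
\end{equation}
In particular, Eq.~\eqref{eq:Lutwak} holds for all compact sets.
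\end{thm}

By Eq.~\eqref{eq:ellipsoid}, ellipsoids give equality. The exponent $-d$ cannot be
lowered, even for convex bodies~\cite{MY}. Among convex bodies, ellipsoids are the
only cases of equality~\cite{MY}. We do not determine whether there are other
cases of equality, beyond modifications by null sets.

Theorem~\ref{thm:main} is deduced from a statement about finitely many subspaces.
It says that, up to a small error, a bound of this type only needs to be tested on
ellipsoids. The {\bf axis ratio} of an ellipsoid is the quotient of its longest
and shortest axes.

\begin{thm}[Finitely many shadows]\label{thm:finite}
For each $0<\eta\le\frac1{20}$ there is a number $\kappa=\kappa(d,k,\eta)$ with the
following property. Let $F_1,\dots,F_M\in G$ and $c_1,\dots,c_M>0$, and assume that
\begin{equation}\label{eq:assumption}
\sum_{i=1}^M c_i\,m(\pi_{F_i}D)^{-d}\le m(D)^{-k}
\end{equation}
for every ellipsoid $D$ of axis ratio at most $\kappa$. Then, for every $L>0$ and
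every Borel set $A\subset B_L$ of positive volume,
\begin{equation}\label{eq:finite}
\frac{(1-10\eta)^d}{1+\eta}\,m(A)\ \le\
\Bigl(\sum_{i=1}^M c_i\,m(A_{F_i})^{-d}\Bigr)^{-1/k}+\eta\,(L+1)^{2d}\,.
\end{equation}
\end{thm}

For a nonnegative Borel function $f$ on $\RR^d$ and $y\in F$, let $f_F(y)$ be the
essential supremum of $f$ on $y+F^\perp$. Norms are taken with respect to $m$.
Theorem~\ref{thm:main} has the following consequences.

\begin{cor}\label{cor:main}
Let $1\le k<d$.
\begin{enumerate}
\item[(a)] {\rm (Means of shadows).} For every Borel set $A$ and every $p\ge -d$,
$$
m(A)^{k/d}\le\Bigl(\int_G m(A_F)^p\,dF\Bigr)^{1/p}\,,
$$
where $p=0$ stands for the geometric mean.
\item[(b)] {\rm (Shadows of functions).} For every nonnegative Borel function $f$,
$$
\|f\|_{d/k}\le\Bigl(\int_G\|f_F\|_1^{-d}\,dF\Bigr)^{-1/d}\,.
$$
\end{enumerate}
Equality holds for balls and for their indicator functions.
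\end{cor}

For $p=1$, part (a) says that the ball has the smallest average shadow among all
sets of its volume. The case $p=0$ is the averaged Loomis--Whitney inequality,
which was obtained for convex bodies in~\cite{MY}. If $F=u^\perp$ for a unit vector
$u$ and $f$ is smooth with compact support, then
$2f_F(y)\le\int|\partial_uf(y+tu)|\,dt$. Hence part (b) with $k=d-1$ implies
Zhang's affine Sobolev inequality~\cite{Zhang}.

\section{Related work and outline of the proofs}

For convex bodies, the cases $k=1$ and $k=d-1$ of Eq.~\eqref{eq:Lutwak} follow from
the Blaschke--Santal\'o inequality and from Petty's projection inequality. Lutwak
obtained the weaker bound for the harmonic mean~\cite{Lutwak2}, and Paouris and
Pivovarov proved the conjecture up to a constant~\cite{PP}. Milman and Yehudayoff
showed that the left hand side of Eq.~\eqref{eq:Lutwak} increases under Steiner
symmetrization~\cite{MY}. Their argument relies on convexity properties of the
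volumes of projections.

Less is available for general sets. When $k=1$, the Brascamp--Lieb--Luttinger
inequality~\cite{BLL} allows the shadows to be replaced by intervals, which leads
back to the convex case. Zhang extended Petty's inequality to non-convex domains,
with projections counted according to multiplicity~\cite{Zhang}. The inequalities
for sections in~\cite{DPP}, combined with H\"older's inequality, give
Eq.~\eqref{eq:main} with a larger constant. Related lower bounds for tomographic
transforms were found by Bennett and Tao~\cite{BT}. We know of no published proof
of the sharp inequality for all compact sets when $k\ge2$.

Our plan follows the treatment of i.i.d.~polarizations in~\cite{BF}. We estimate
the expected drop of a functional under a random step, and use compactness to
reach a configuration where no drop is possible. The step is constructed in
Section~\ref{sec:translates}. We regard $\RR^d$ as a subspace of $\RR^N$, and
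polarize the family of translates of $A$ as a function of the parameter
$z\in\RR^N$. Each polarization replaces two sets by their union and their
intersection. The expected volume of a random member of the family therefore
stays {\em exactly} the same, however rough $A$ may be. This identity takes the
place of a second variation formula.

To first order, a boundary point with normal $\nu$ moves outward by
$z\cdot\tau(\nu)$, where $\tau$ is a composition of folding maps. We show that
$\tau$ can be made to approximate
\begin{equation}\label{eq:Gamma}
\Gamma(\nu)=\tfrac1{\sqrt2}\,(1,\nu\otimes\nu)\,,\qquad\nu\in\SS^{d-1}\,,
\end{equation}
where symmetric matrices carry the Hilbert--Schmidt inner product. The reason is
the elementary inequality
\begin{equation}\label{eq:contract}
\Gamma(\nu)\cdot\Gamma(\nu')=\tfrac12\bigl(1+(\nu\cdot\nu')^2\bigr)\ \ge\ \nu\cdot\nu'\,.
\end{equation}

Section~\ref{sec:drop} contains the estimate for the expected drop. The normals of
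one shadow lie in a $k$-dimensional subspace, while the normals of all shadows
together are isotropic in suitable coordinates. Individual shadows then fluctuate
more than their average, and the excess is just sufficient for the exponent $-d$.
In Section~\ref{sec:finite}, we add small terms to the functional that involve a
convex body $K\supset A$. They ensure that a minimizer exists, and the estimate
for the drop forces its body $K$ to have almost constant width. The isoperimetric
and isodiametric inequalities then finish the proof.

Several ingredients have precedents. Random sets whose volume is a martingale
appear in the evolving set process of Morris and Peres~\cite{MP}. The comparison in
Eq.~\eqref{eq:contract}, and the interpolation of Gram matrices by which we exploit
it, are familiar from Slepian's lemma~\cite{Slepian}. Summing second variations
over a family of test functions after normalizing by the symmetry group is an idea
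of Hersch~\cite{Hersch}. It was applied to sharp integral inequalities by Frank and
Lieb~\cite{FL}, and quadratic test functions were used in affine geometry by
Milman~\cite{Milman}. Our normalization is a variant of Petty's minimal surface
position~\cite{Petty}.

We use standard facts about sets of finite perimeter and convex bodies
from~\cite{Maggi} and~\cite{Schneider}.

\section{Polarized translates}\label{sec:translates}

Let $\RR^d\subset\RR^N$. In this section, $F$ is any non-zero subspace of $\RR^d$,
possibly $\RR^d$ itself, and $\pi_F$ is extended to the orthogonal projection from
$\RR^N$ onto $F$. If $E\subset F$ has finite perimeter and $j=\dim F$, we denote by
$\Sigma_E$ the image of $\omega_j^{-1}\mathcal H^{j-1}$ on the reduced boundary
$\partial^*E$ under the outer normal. This is a measure on $\SS^{d-1}\cap F$, whose
total mass we call $\Per(E)$. The isoperimetric inequality reads
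$\Per(E)\ge j\,m(E)^{1-1/j}$ for $0<m(E)<\infty$.

For a unit vector $u\in\RR^N$, define the reflection $\sigma_u$ and, as
in~\cite{BF}, the {\bf folding map} $\tau_u$ by
$$
\sigma_uz=z-2(z\cdot u)\,u\,,\qquad\tau_uz=z-2[z\cdot u]^+u\,.
$$
Folding maps preserve norms and are $1$-Lipschitz. The {\bf polarization} of a
family of sets $(E^z)_{z\in\RR^N}$ with respect to $u$ is the family
$$
z\ \longmapsto\ \begin{cases}E^z\cup E^{\sigma_uz}\,,&\text{if }z\cdot u\le0\,,\\
E^z\cap E^{\sigma_uz}\,,&\text{if }z\cdot u\ge0\,.\end{cases}
$$
In other words, the function $z\mapsto\Chi_{E^z}(x)$ is polarized for each $x$.

Fix unit vectors $u_1,\dots,u_n$, and set $\tau=\tau_{u_n}\circ\dots\circ\tau_{u_1}$.
Given $E\subset F$, start from the translates $E^z=E+\pi_Fz$, and polarize with
respect to $u_1,\dots,u_n$ in this order. We denote the resulting family by
$(T_zE)_{z\in\RR^N}$. For $\eps>0$, the set $T_{\eps z}E$ is built from $2^n$
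translates $E+\eps q$, with $|q|\le|z|$, by taking unions and intersections. The
vectors $q$ and the formula do not depend on $E$ or $\eps$. If $m(E)<\infty$, then
the indicator of $T_zE$ depends continuously on $z$ in $L_1$.

Throughout, $Z$ is uniformly distributed on the sphere of radius $\sqrt N$ in
$\RR^N$. Thus $\EE(Z)=0$, and $\EE((Z\cdot X)^2)=|X|^2$ for all $X\in\RR^N$.

\begin{lem}[Polarization identities]\label{lem:identities}
Let $E\subset F$ and $A\subset\RR^d$ be Borel sets.
\begin{enumerate}
\item[(a)] If $\pi_FA\subset E$, then $\pi_FT_zA\subset T_zE$.
\item[(b)] If $E=\{y\in F:y\cdot\nu\le t\}$ for a unit vector $\nu\in F$, then
$$T_zE=\{y\in F:y\cdot\nu\le t+z\cdot\tau(\nu)\}\,.$$
\item[(c)] For all $\eps>0$ and every linear isomorphism $g$ of $F$ onto a
Euclidean space,
$$
\EE(m(T_{\eps Z}E))=m(E)\,,\qquad\EE(\Per(gT_{\eps Z}E))\le\Per(gE)\,.
$$
\end{enumerate}
\end{lem}

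\begin{proof}
The inclusion in (a) holds for the translates, and it is preserved by unions and
intersections. For (b), observe that for every $e\in\RR^N$,
$$
z\cdot\tau_ue=\begin{cases}\max\{z\cdot e,\ \sigma_uz\cdot e\}\,,&\text{if }z\cdot u\le0\,,\\
\min\{z\cdot e,\ \sigma_uz\cdot e\}\,,&\text{if }z\cdot u\ge0\,.\end{cases}
$$
Hence polarizing the family $\{y\cdot\nu\le t+z\cdot e\}$ replaces $e$ by
$\tau_ue$. The family of translates has this form with $e=\nu$.

For (c), we use that $m(E\cup E')+m(E\cap E')=m(E)+m(E')$, and
$$
\Per(E\cup E')+\Per(E\cap E')\le\Per(E)+\Per(E')\,.
$$
Since $Z$ and $\sigma_uZ$ have the same distribution, each polarization preserves
the expected volume and does not increase the expected perimeter. The same applies
to the images under $g$, which commutes with unions and intersections.
\end{proof}

The next lemma extends part (b) to sets of finite perimeter. For unions of
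translates, such a formula is due to Kiderlen and Rataj~\cite{KR}.

\begin{lem}[First variation]\label{lem:first}
If $E\subset F$ has finite volume and finite perimeter, then
$|m(T_zE)-m(E)|\le2^n|z|\,\Per(E)$, and
$$
\lim_{\eps\to0^+}\frac{m(T_{\eps z}E)-m(E)}{\eps}=z\cdot\int\tau\,d\Sigma_E\,.
$$
\end{lem}

\begin{proof}
By scaling, we may take $|z|\le1$. In this proof, balls lie in $F$, integrals are
taken with respect to ordinary Lebesgue measure, and $\mu$ is the restriction of
$\mathcal H^{j-1}$ to $\partial^*E$. Set $f_\eps=\Chi_{T_{\eps z}E}-\Chi_E$. Since
$|f_\eps|\le\sum_q|\Chi_{E+\eps q}-\Chi_E|$, the translation estimate for functions
of bounded variation gives the first claim. Its local version shows that
$$
\int_{B_\eps(y)}f_\eps=\eps\,\mu(B_{2\eps}(y))\,g_\eps(y)
$$
for a function with $|g_\eps|\le2^n$. We integrate over $y$ and apply Fubini's
theorem to both sides. The result is
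\begin{equation}\label{eq:blowup}
\frac1\eps\int_Ff_\eps=\frac1{\omega_j}\int_{\partial^*E}\int_{B_2}
g_\eps(x+\eps y)\,dy\,d\mu(x)\,.
\end{equation}

Fix $x\in\partial^*E$, with outer normal $\nu$. By De Giorgi's theorem,
$(E-x)/\eps$ converges locally in $L_1$ to $H=\{y\cdot\nu\le0\}$, and the perimeter
measures converge weakly to $\mathcal H^{j-1}$ on $\partial H$. Since
$T_z((E-x)/\eps)=(T_{\eps z}E-x)/\eps$, it follows for $|y|<2$ that
$$
g_\eps(x+\eps y)\ \longrightarrow\
\frac{\int_{B_1(y)}f}{\mathcal H^{j-1}(\partial H\cap B_2(y))}\,,
\qquad\mbox{where}\ f=\Chi_{T_zH}-\Chi_H\,.
$$
The limit depends only on $t=y\cdot\nu$, and its denominator is the area of the
slice of $B_2$ at height $t$. Its integral over $B_2$ therefore equals
$$
\int_{-2}^2\int_{B_1(t\nu)}f\ dt=\omega_j\,z\cdot\tau(\nu)\,,
$$
by Lemma~\ref{lem:identities}b and because $|z\cdot\tau(\nu)|\le1$. The claim follows
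from Eq.~\eqref{eq:blowup} by dominated convergence.
\end{proof}

It remains to choose the polarizations.

\begin{lem}[Approximation by folding maps]\label{lem:folding}
For every $\delta>0$, there are a dimension $N$, unit vectors
$u_1,\dots,u_n\in\RR^N$, and a linear isometry $\iota$ from the target space of
$\Gamma$ into $\RR^N$, such that
\begin{equation}\label{eq:folding}
|\tau(\nu)-\iota\Gamma(\nu)|\le\delta\qquad\mbox{for all}\ \nu\in\SS^{d-1}\,.
\end{equation}
\end{lem}

\begin{proof}
Identify the target of $\Gamma$ with $\RR^{d'}\supset\RR^d$, where
$d'=1+d(d+1)/2$. Choose a $\frac\delta4$-net $\nu_1,\dots,\nu_J$ in $\SS^{d-1}$. Set
$N=d'+J$, and let $e_1,\dots,e_J$ be an orthonormal basis of $(\RR^{d'})^\perp$. We
may assume that $\delta<1$. Consider the unit vectors
$$
x_i=\cos\tfrac\delta4\ \nu_i+\sin\tfrac\delta4\ e_i\,,\qquad
y_i=\cos\tfrac\delta4\ \Gamma(\nu_i)+\sin\tfrac\delta4\ e_i\,.
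$$
Their Gram matrices are positive definite, and $x_i\cdot x_j\le y_i\cdot y_j$ by
Eq.~\eqref{eq:contract}. The segment between the two matrices is a compact subset
of the open cone of positive definite matrices. By following it closely, we can
pass from the first matrix to the second through finitely many positive definite
matrices, raising just one symmetric pair of off-diagonal entries in each step.

Each step can be realized by a single fold. Indeed, let $x_1,\dots,x_J$ now denote
the current vectors, and suppose that the entry $(i,j)$ is to be raised. The new
matrix is the Gram matrix of $J$ vectors in $\RR^N$. After an orthogonal
transformation, these agree with $x_l$ for $l\ne i$. Call the remaining vector
$x_i'$, and set $u=(x_i-x_i')/|x_i-x_i'|$. Then
$$
u\cdot x_i>0\,,\qquad u\cdot x_j<0\,,\qquad u\cdot x_l=0\quad(l\ne i,j)\,.
$$
Thus $\tau_u$ maps $x_i$ to $x_i'$ and fixes the other vectors.

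The composition $\tau$ of these folds maps the original vectors $x_i$ to $\iota y_i$,
for some orthogonal transformation $\iota$ of $\RR^N$. Both $\tau$ and $\Gamma$ are
$1$-Lipschitz, the latter by Eq.~\eqref{eq:contract}. If
$|\nu-\nu_i|\le\frac\delta4$, then
$|\tau(\nu)-\iota\Gamma(\nu)|\le|\nu-x_i|+|y_i-\Gamma(\nu)|\le\delta$.
\end{proof}

\section{The expected drop}\label{sec:drop}

From now on, $T_z$ is defined by the polarizations of Lemma~\ref{lem:folding}, and
we write $\Gamma$ for $\iota\Gamma$. The constants in error terms $O(\delta)$ may
depend on the sets being deformed, but not on $\delta$, $N$, or $n$. We always let
$\eps\to0$ before $\delta\to0$.

For a convex body $K\subset\RR^d$ with support function $h_K$, let
$$
b(\theta)=\tfrac12\bigl(h_K(\theta)+h_K(-\theta)\bigr)\,,\qquad
\Psi(K)=\int_{\SS^{d-1}}b(\theta)^{-d}\,d\theta\,,
$$
where $d\theta$ is the uniform probability measure. The half-width $b$ extends to a
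norm on $\RR^d$, and $\Psi(K)$ is the volume of its unit ball. Hence $\Psi$ is
invariant under volume-preserving affine maps, and $\Psi(D)=1/m(D)$ for ellipsoids.
On the sphere, we set $\rho=1/b$, with extreme values $\rho_{\min}$ and
$\rho_{\max}$. We write $\langle\,\cdot\,\rangle$ for the average with respect to
$\Psi(K)^{-1}\rho^d\,d\theta$.

We will need bodies of the form $K=C+D_0$, where $C$ is a convex body and $D_0$ is
a centered ellipsoid. For small $z$, define the convex bodies
$$
C^z=\{x:x\cdot\theta\le h_C(\theta)+z\cdot\tau(\theta)\ \ \forall\theta\in\SS^{d-1}\}\,,
\qquad K^z=C^z+D_0\,.
$$
By Lemma~\ref{lem:identities}a,b,
\begin{equation}\label{eq:hull}
T_zC\subset C^z\,,\qquad h_{K^z}\le h_K+z\cdot\tau\,.
\end{equation}

\begin{lem}[Volume of the enclosing body]\label{lem:hull}
If $K=C+D_0$ and $0<\alpha\le1$, then
$$
\limsup_{\eps\to0^+}\frac{\EE\bigl(m(K^{\eps Z})^{1+\alpha}\bigr)-m(K)^{1+\alpha}}{\eps^2}
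\ \le\ \alpha\,d^4\rho_{\max}^2\,m(K)^{1+\alpha}+O(\delta)\,.
$$
\end{lem}

\begin{proof}
Choose orthonormal coordinates on $\RR^N$ in which
$\Gamma=(\Gamma_1,\dots,\Gamma_{d'},0,\dots,0)$, with functions $\Gamma_l$ that do not
depend on $\delta$. Extend them to $\RR^d$ as positively homogeneous functions of
degree one. They are smooth on the sphere, and hence are differences of support
functions. For small $z$, the function $h_{D_0}+z\cdot\Gamma$ is convex, so
$h_K+z\cdot\Gamma$ is the support function of a convex body $L^z$. By multilinearity
of mixed volumes and mixed area measures, $m(L^z)$ and $\Sigma_{L^z}$ are
polynomials in $z_1,\dots,z_{d'}$ whose coefficients depend only on $K$.

We claim that the Laplacian of $z\mapsto m(L^z)$ vanishes at $z=0$. It is a multiple
of the sum of mixed volumes $\sum_lV(\Gamma_l,\Gamma_l,K,\dots,K)$. By continuity, it
suffices to show that this sum vanishes for bodies with smooth support function.
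In that case it is a multiple of
$$
\int_{\SS^{d-1}}\mathcal D\Bigl(\sum_l\Gamma_l\,\nabla^2\Gamma_l\,,\ \nabla^2h_K,\dots,
\nabla^2h_K\Bigr)\,d\theta\,,
$$
where $\mathcal D$ is the mixed discriminant and the Hessians are restricted to
$\theta^\perp$. For $y\perp\theta$, Eq.~\eqref{eq:contract} gives
$$
\sum_l\Gamma_l(\theta)\Gamma_l(\theta+y)
=\frac12\Bigl(\sqrt{1+|y|^2}+\frac1{\sqrt{1+|y|^2}}\Bigr)=1+O(|y|^4)\,.
$$
So the first argument of $\mathcal D$ is zero, which proves the claim.

By Minkowski's first inequality and Eq.~\eqref{eq:hull},
$$
d\,m(K^z)^{1/d}m(L^z)^{1-1/d}\le\int h_{K^z}\,d\Sigma_{L^z}\le d\,m(L^z)+r(z)\,,
$$
where $r(z)=\int z\cdot(\tau-\Gamma)\,d\Sigma_{L^z}$. Therefore
$$
m(K^z)\le P(z):=m(L^z)\Bigl(1+\frac{r(z)}{d\,m(L^z)}\Bigr)^d\,.
$$
We have $r(0)=0$. By Eq.~\eqref{eq:folding}, and because $\Sigma_{L^z}$ involves only
$d'$ coordinates, $|\nabla r(0)|$ and $\Delta r(0)$ are $O(\delta)$. It follows that
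$P$ is smooth near zero, with
$$
P(0)=m(K)\,,\qquad\nabla P(0)=\int\tau\,d\Sigma_K\,,\qquad\Delta P(0)=O(\delta)\,.
$$
By Taylor's formula, the upper limit in the lemma is at most
$$
\tfrac12\Delta(P^{1+\alpha})(0)\le\alpha\,m(K)^{\alpha-1}\Per(K)^2+O(\delta)\,.
$$
By John's theorem, $K$ contains a ball of radius $1/(d\rho_{\max})$. Placing its
center at the origin in the formula $d\,m(K)=\int h_K\,d\Sigma_K$, we find that
$\Per(K)\le d^2\rho_{\max}\,m(K)$.
\end{proof}

Now fix $\eta>0$, subspaces $F_1,\dots,F_M\in G$, and weights $c_i>0$. Given a convex
body $K$ and sets $E_i\subset F_i$ of finite perimeter and positive finite volume,
we define
\begin{equation}\label{eq:Phi}
\Phi=\sum_{i=1}^Mc_i\,m(E_i)^{-d}+\eta\,\Psi(K)^k\,.
\end{equation}
We also set
$$
p_0=\frac{\eta\Psi(K)^k}{\Phi}\,,\quad a_0=\langle\rho\rangle\,,\qquad
p_i=\frac{c_i\,m(E_i)^{-d}}{\Phi}\,,\quad a_i=\frac{\Per(E_i)}{k\,m(E_i)}\quad(i\ge1)\,.
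$$
Then $\sum_{i\ge0}p_i=1$, and $a:=\sum_{i\ge0}p_ia_i$ is the total mass of the measure
$$
\Sigma=p_0\,\frac{\rho^{d+1}d\theta}{\Psi(K)}+\sum_{i=1}^Mp_i\,\frac{\Sigma_{E_i}}{k\,m(E_i)}
$$
on $\SS^{d-1}$. We call the data {\bf isotropic} if
$\int\nu\otimes\nu\,d\Sigma$ is a multiple of the identity.

A map $\Lambda\in SL(d)$ transforms the data as follows. Let
$F_i'=(\Lambda F_i^\perp)^\perp$, and let $g_i:F_i'\to F_i$ be the linear isomorphism
with $\pi_{F_i}\Lambda^{-1}=g_i\pi_{F_i'}$ on $\RR^d$. We set
\begin{equation}\label{eq:change}
K'=\Lambda K\,,\qquad E_i'=g_i^{-1}E_i\,,\qquad c_i'=c_i\,m(\pi_{F_i}\Lambda^{-1}B)^{-d}\,.
\end{equation}
Then $\Lambda$ maps the cylinder $E_i+F_i^\perp$ onto $E_i'+F_i'^\perp$. Since
$m(\pi_{F_i}\Lambda^{-1}B)=|\det g_i|$, the numbers $\Phi$ and $p_i$ do not change.

\begin{lem}[Change of variables]\label{lem:position}
There exists $\Lambda\in SL(d)$ such that the transformed data are isotropic.
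\end{lem}

\begin{proof}
For every centered ellipsoid $D$, we have
$\int h_{\Lambda D}\,d\Sigma'=\int h_D\,d\Sigma$. For the first term of $\Sigma$, this is
the $SL(d)$-invariance of spherical integrals of functions that are homogeneous of
degree $-d$. For the other terms, it follows from
$\pi_{F_i}D=g_i\pi_{F_i'}\Lambda D$ and the transformation rule
$\int h_{gL}\,d\Sigma_{gE}=|\det g|\int h_L\,d\Sigma_E$.

Since $\Sigma$ dominates a positive multiple of $d\theta$, the integral
$\int h_D\,d\Sigma$ attains its minimum among centered ellipsoids of volume one. Let
$\Lambda$ map a minimizer to $B$. For each symmetric matrix $S$ of trace zero,
$\int|e^{tS}\nu|\,d\Sigma'$ is then minimal at $t=0$. Hence
$\int\nu\cdot S\nu\,d\Sigma'=0$.
\end{proof}

The following estimate is the central step of the proof.

\begin{lem}[Expected drop of $\Phi^{-1/k}$]\label{lem:key}
Assume that the data are isotropic and $K=C+D_0$. Let $\Phi_z$ be given by
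Eq.~\eqref{eq:Phi}, with $T_zE_i$ and $K^z$ in place of $E_i$ and $K$. Then
$$
\liminf_{\eps\to0^+}\frac{\Phi^{-1/k}-\EE\bigl(\Phi_{\eps Z}^{-1/k}\bigr)}{\eps^2}
\ \ge\ \frac{d(d+1)}2\,p_0\,\Phi^{-1/k}\,\bigl\langle(\rho-a)^2\bigr\rangle-O(\delta)\,.
$$
\end{lem}

\begin{proof}
Define vectors in $\RR^N$ by
$$
X_\theta=\rho(\theta)\,\frac{\tau(\theta)+\tau(-\theta)}2\,,\quad X_0=\langle X_\theta\rangle\,,
\quad X_i=\frac1{k\,m(E_i)}\int\tau\,d\Sigma_{E_i}\quad(i\ge1)\,,
$$
and let $X=\sum_{i\ge0}p_iX_i$. Write $m(T_{\eps Z}E_i)=m(E_i)(1+k\xi_i)$. By
Lemmas~\ref{lem:identities}c and~\ref{lem:first}, $\EE(\xi_i)=0$, and $\xi_i/\eps$
converges boundedly to $Z\cdot X_i$. By Eq.~\eqref{eq:hull},
$$
\frac{\Phi_{\eps Z}}\Phi\ \ge\ 1+Y:=\sum_{i\ge1}p_i(1+k\xi_i)^{-d}
+p_0\bigl\langle(1+\eps Z\cdot X_\theta)^{-d}\bigr\rangle^k\,.
$$
Here $Y=O(\eps)$, uniformly in $Z$. We expand to second order. The linear terms have
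mean zero, so that
\begin{align*}
\EE(Y)&=\frac{dk\,\eps^2}2\Bigl\{k(d+1)\sum_{i\ge1}p_i|X_i|^2\\
&\hspace{2.2cm}+p_0\bigl[(d+1)\langle|X_\theta|^2\rangle+d(k-1)|X_0|^2\bigr]\Bigr\}+o(\eps^2)\,,\\
\EE(Y^2)&=d^2k^2\eps^2|X|^2+o(\eps^2)\,.
\end{align*}
Since $(1+Y)^{-1/k}=1-\frac1kY+\frac{k+1}{2k^2}Y^2+O(\eps^3)$, the lower limit in the
lemma is at least $\frac d2\,\Phi^{-1/k}Q$, where
\begin{align*}
Q&=k(d+1)\sum_{i\ge1}p_i|X_i|^2+p_0\bigl[(d+1)\langle|X_\theta|^2\rangle+d(k-1)|X_0|^2\bigr]\\
&\qquad-d(k+1)|X|^2\,.
\end{align*}

We now replace $\tau$ by $\Gamma$ in all these vectors, which changes $Q$ by
$O(\delta)$. If $\mu$ is a measure of mass $s$ on the unit sphere of a
$j$-dimensional subspace, then the matrix $\int\nu\otimes\nu\,d\mu$ has trace $s$
and rank at most $j$. Hence
$$
\Bigl|\int\Gamma\,d\mu\Bigr|^2=\frac12\Bigl(s^2+\Bigl|\int\nu\otimes\nu\,d\mu\Bigr|^2\Bigr)
\ \ge\ \frac{j+1}{2j}\,s^2\,,
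$$
with equality if the matrix is a multiple of the identity on the subspace. Since
$\Gamma$ is even, we have $|X_\theta|=\rho(\theta)$ and $X=\int\Gamma\,d\Sigma$. It
follows that
$$
|X_i|^2\ge\frac{k+1}{2k}\,a_i^2\quad(i\ge1)\,,\qquad|X_0|^2\ge\frac{d+1}{2d}\,a_0^2\,,
\qquad|X|^2=\frac{d+1}{2d}\,a^2\,,
$$
where the last identity uses isotropy. Therefore
\begin{align*}
\frac{2Q}{d+1}&\ge(k+1)\sum_{i\ge1}p_ia_i^2+p_0\bigl[2\langle\rho^2\rangle+(k-1)a_0^2\bigr]-(k+1)a^2\\
&=(k+1)\sum_{i\ge1}p_i(a_i-a)^2+p_0\bigl[2\langle(\rho-a)^2\rangle+(k-1)(a_0-a)^2\bigr]\\
&\ge2p_0\,\langle(\rho-a)^2\rangle\,.
\end{align*}
In the second line, we have used that $\sum_{i\ge0}p_i=1$ and $\sum_{i\ge0}p_ia_i=a$.
\end{proof}

The last lemma converts a small drop into uniform control of the width.

\begin{lem}[Almost constant width]\label{lem:width}
If $0<t\le\frac1{20}$ and $\langle(\rho-a)^2\rangle\le t^{d+2}\rho_{\max}^2$, then
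$\rho_{\max}\le2\rho_{\min}$ and $\rho_{\min}\ge(1-10t)\,a$.
\end{lem}

\begin{proof}
Let $L=\{b\le1\}$, and extend $\rho$ by $\rho(x)=|x|/b(x)$. Then
$\langle\,\cdot\,\rangle$ is the average over $L$ with respect to volume. Fix
$x_0\in\partial L$, and consider the subset $(1-t)x_0+tL$ of $L$. Its points $x$
satisfy $1-2t\le b(x)\le1$ and $|x-x_0|\le2t\rho_{\max}$. Since $\rho(x_0)=|x_0|$,
$$
|\rho(x)-\rho(x_0)|\le\rho(x)(1-b(x))+|x-x_0|\le4t\rho_{\max}\,.
$$
The subset has volume $t^dm(L)$, so it contains a point with
$|\rho(x)-a|\le t\rho_{\max}$. Hence $|\rho-a|\le5t\rho_{\max}$ everywhere. This gives
$\rho_{\min}\ge(1-10t)\rho_{\max}\ge\frac12\rho_{\max}$. It also gives
$\rho_{\max}\le2a$, and then $\rho_{\min}\ge a-10ta$.
\end{proof}

\section{Finitely many shadows}\label{sec:finite}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We first fix the constants. Set
$$
c_*=d^{\,d-k}\,\frac{\omega_k\omega_{d-k}}{\omega_d}\,,\qquad
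\gamma=\eta\,d^{-d(k+1)}\bigl((c_*/\eta)^d+\eta\bigr)^{-1-1/k}\,,
$$
and $\alpha=\min\{1,\gamma\,\eta^{d+2}d^{-4}\}$. There is a number $R$ such that every
convex body of volume at most $\eta^{-1/\alpha}$ that contains a unit ball has
diameter at most $R$. We take $\kappa=dR$. All these numbers depend only on $d$, $k$,
and $\eta$.

Assume Eq.~\eqref{eq:assumption}. A {\bf configuration} consists of a convex body $C$
and bounded Borel sets $E_i\subset F_i$ of finite perimeter, such that
$$
\Omega=C\cap\bigcap_{i=1}^M(E_i+F_i^\perp)
$$
has positive volume. Set $K=C+B$, and define $\Phi$ by Eq.~\eqref{eq:Phi}. For a
parameter $\lambda>0$, consider
$$
\I=\Phi^{-1/k}+\eta\,m(K)^{1+\alpha}+\lambda\sum_{i=1}^M\Per(E_i)\,,\qquad
\beta=\inf\frac{\I}{m(\Omega)}\,,
$$
where the infimum runs over all configurations. We will show that
\begin{equation}\label{eq:beta}
\beta\ge\frac{(1-10\eta)^d}{1+\eta}\,.
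\end{equation}
We may assume that $\beta<1$.

\smallskip
{\em Step 1: The infimum is attained.} If $\I<m(\Omega)$, then
\begin{equation}\label{eq:apriori}
\eta\le\eta\,m(K)\le\eta\,m(K)^{1+\alpha}\le m(\Omega)\le m(K)\,,
\end{equation}
because $m(K)\ge1$. Thus $m(K)\le\eta^{-1/\alpha}$, and $K$ has diameter at most $R$.
After translating the members of a minimizing sequence, we may assume that
$C\subset B_R$. Replacing $E_i$ by $E_i\cap B_R$ leaves $\Omega$ unchanged and does not
increase $\I$, since intersection with a convex set does not increase perimeter.
The perimeters are bounded by $\lambda^{-1}\eta^{-1/\alpha}$. Along a subsequence, the
bodies $C$ converge in Hausdorff distance and the sets $E_i$ converge in $L_1$. Then
$m(\Omega)$ converges to the corresponding volume for the limit, which is at least
$\eta$. In particular, the limit is a configuration. Since $\Phi$ and $m(K)$ converge
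and perimeter is lower semicontinuous, it is a minimizer. We fix it for Steps 2--4.

\smallskip
{\em Step 2: The weight of $K$ is bounded from below.} By John's theorem, after a
translation there is a centered ellipsoid $D$ with $D\subset K\subset dD$. Its
semi-axes lie between $1/d$ and $R$, so Eq.~\eqref{eq:assumption} applies to it. Among
parallel sections of $dD$, the central one is the largest, and
$m(D\cap F^\perp)\,m(\pi_FD)=m(D)$. By Eq.~\eqref{eq:apriori} and Fubini's theorem,
$$
\eta\,m(D)\le m(\Omega)\le c_*\,m(E_i)\,\frac{m(D)}{m(\pi_{F_i}D)}\,.
$$
Moreover, $d^{-d}\le\Psi(K)\,m(D)\le1$. It follows that
$\Phi\le((c_*/\eta)^d+\eta)\,m(D)^{-k}$. Since $m(\Omega)\le d^dm(D)$, we obtain
\begin{equation}\label{eq:weight}
p_0\,\Phi^{-1/k}=\eta\,\Psi(K)^k\,\Phi^{-1-1/k}\ \ge\ \gamma\,m(\Omega)\,.
\end{equation}

\smallskip
{\em Step 3: The random step.} Apply the map $\Lambda$ of Lemma~\ref{lem:position}.
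The transformed data $E_i'$ and $K'=\Lambda C+\Lambda B$ are isotropic. In the rest of
the proof, $\rho$, $a_i$, $a$, and $\langle\,\cdot\,\rangle$ refer to these data. For
small $z$, the sets
$$
\Lambda^{-1}(\Lambda C)^z\,,\qquad g_iT_zE_i'\quad(i=1,\dots,M)
$$
form a configuration, whose intersection $\Omega_z$ contains
$\Lambda^{-1}T_z\Lambda\Omega$ by Lemma~\ref{lem:identities}a and Eq.~\eqref{eq:hull}.
The value of $\I$ on this configuration is
$$
\I_z=\Phi_z^{-1/k}+\eta\,m\bigl((K')^z\bigr)^{1+\alpha}
+\lambda\sum_{i=1}^M\Per(g_iT_zE_i')\,,
$$
where $\Phi_z$ is formed from the transformed data. By minimality and
Lemma~\ref{lem:identities}c,
$$
\EE(\I_{\eps Z})\ \ge\ \beta\,\EE(m(\Omega_{\eps Z}))\ \ge\ \beta\,m(\Omega)=\I\,.
$$
By the same lemma, the expectation of the perimeter term does not increase. We
estimate the other two terms with Lemmas~\ref{lem:key} and~\ref{lem:hull}. Letting
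$\eps\to0$ and then $\delta\to0$, we arrive at
$$
p_0\,\Phi^{-1/k}\,\langle(\rho-a)^2\rangle\ \le\
\alpha\,d^4\rho_{\max}^2\cdot\eta\,m(K)^{1+\alpha}\,.
$$
By Eqs.~\eqref{eq:apriori} and~\eqref{eq:weight} and the choice of $\alpha$, this
implies that $\langle(\rho-a)^2\rangle\le\eta^{d+2}\rho_{\max}^2$.
Lemma~\ref{lem:width} yields
\begin{equation}\label{eq:round}
\rho_{\max}\le2\rho_{\min}\,,\qquad\rho_{\min}\ge(1-10\eta)\,a\,.
\end{equation}

\smallskip
{\em Step 4: The value at the minimizer.} The diameter of $K'$ is $2/\rho_{\min}$. By
the isodiametric inequality,
\begin{equation}\label{eq:upper}
m(\Omega)\le m(K')\le\rho_{\min}^{-d}\le(1-10\eta)^{-d}a^{-d}\,.
\end{equation}
The body $\tilde K=\frac12(K-K)$ satisfies $B\subset\tilde K\subset B_{R/2}$, and
$$
\rho_{\min}\tilde K\subset\Lambda^{-1}B\subset\rho_{\max}\tilde K\,.
$$
By Eq.~\eqref{eq:round}, the ellipsoid $\Lambda^{-1}B$ has axis ratio at most $R$. Its
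volume is one, so Eqs.~\eqref{eq:assumption} and~\eqref{eq:change} give
$\sum_ic_i'\le1$.

The isoperimetric inequality says that $a_i\ge m(E_i')^{-1/k}$ for $i\ge1$. Jensen's
inequality gives $a_0^{-d}\le\langle\rho^{-d}\rangle=1/\Psi(K)$. With a second
application of Jensen's inequality,
$$
a^{-dk}\le\sum_{i\ge0}p_i\,a_i^{-dk}\le\frac{\eta+\sum_{i\ge1}c_i'}{\Phi}\le\frac{1+\eta}\Phi\,.
$$
Together with Eq.~\eqref{eq:upper}, this shows that
$$
\I\ \ge\ \Phi^{-1/k}\ \ge\ \frac{a^{-d}}{1+\eta}\ \ge\ \frac{(1-10\eta)^d}{1+\eta}\,m(\Omega)\,,
$$
which is Eq.~\eqref{eq:beta}.

\smallskip
{\em Step 5: Removing the perimeter term.} Eq.~\eqref{eq:beta} holds for every
$\lambda>0$. We fix any configuration with $C=B_L$ and let $\lambda\to0$. Since
$m(K)^{1+\alpha}\le(L+1)^{2d}$ and $\Phi\ge\sum c_i\,m(E_i)^{-d}$, we obtain
$$
\frac{(1-10\eta)^d}{1+\eta}\,m(\Omega)\le
\Bigl(\sum_{i=1}^Mc_i\,m(E_i)^{-d}\Bigr)^{-1/k}+\eta\,(L+1)^{2d}\,.
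$$
Both sides are continuous under convergence of the $E_i$ in $L_1$, so the inequality
extends to all bounded Borel sets $E_i$ with $m(\Omega)>0$. For $E_i=A_{F_i}$, the set
$\Omega$ contains almost every point of $A$. This proves Eq.~\eqref{eq:finite}.
\end{proof}

\section{Borel sets and functions}

To pass to the full Grassmannian, we choose the subspaces at random.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $A\subset B_L$. By Fubini's theorem, $m(A_F)$ is bounded away from
zero, so the left hand side of Eq.~\eqref{eq:main} is a positive finite number $J$.
Fix $0<\eta\le\frac1{20}$, and let $F_1,F_2,\dots$ be independent and uniformly
distributed on $G$. By the strong law of large numbers, almost surely
$$
\frac1M\sum_{i=1}^Mm(A_{F_i})^{-d}\longrightarrow J\qquad(M\to\infty)\,,
$$
and the empirical measures converge weakly to $dF$. Fix such a sequence.

As $D$ ranges over the centered ellipsoids of volume one and axis ratio at most
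$\kappa$, the functions $F\mapsto m(\pi_FD)^{-d}$ form a compact set in the uniform
norm. By Eq.~\eqref{eq:ellipsoid}, their empirical means converge to one, uniformly
in $D$. Since Eq.~\eqref{eq:assumption} is invariant under translation and dilation of
$D$, it holds for large $M$ with $c_i=1/((1+\eta)M)$. We apply
Theorem~\ref{thm:finite} and let $M\to\infty$ to obtain
$$
\frac{(1-10\eta)^d}{1+\eta}\,m(A)\le(1+\eta)^{1/k}J^{-1/k}+\eta\,(L+1)^{2d}\,.
$$
Letting $\eta\to0$ gives Eq.~\eqref{eq:main}.

If $A$ is unbounded, we apply this to $A\cap B_L$, whose shadows are contained in
those of $A$, and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (a) follows from Theorem~\ref{thm:main}, because power means increase with the
exponent. For part (b), note that the shadow of the level set $\{f>t\}$ on $F$ is
$\{f_F>t\}$. Hence
\begin{align*}
\|f\|_{d/k}&\le\int_0^\infty m(\{f>t\})^{k/d}\,dt\\
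&\le\int_0^\infty\Bigl(\int_Gm(\{f_F>t\})^{-d}\,dF\Bigr)^{-1/d}dt\\
&\le\Bigl(\int_G\|f_F\|_1^{-d}\,dF\Bigr)^{-1/d}\,.
\end{align*}
The first line is Minkowski's integral inequality, applied to the layer-cake
representation of $f$. The second line is Theorem~\ref{thm:main}, and the third is
the reverse Minkowski inequality for the exponent $-d$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} J.~Bennett and T.~Tao, \emph{Adjoint Brascamp--Lieb inequalities},
arXiv:2306.16558.

\bibitem{BLL} H.~J. Brascamp, E.~H. Lieb, and J.~M. Luttinger, \emph{A general
rearrangement inequality for multiple integrals}, J. Funct. Anal. \textbf{17} (1974),
227--237.

\bibitem{BF} A.~Burchard and M.~Fortier, \emph{Random polarizations}, Adv. Math.
\textbf{234} (2013), 550--573; arXiv:1104.4103.

\bibitem{DPP} S.~Dann, G.~Paouris, and P.~Pivovarov, \emph{Bounding marginal densities
via affine isoperimetry}, Proc. Lond. Math. Soc. \textbf{113} (2016), 140--162.

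\bibitem{FL} R.~L. Frank and E.~H. Lieb, \emph{A new, rearrangement-free proof of the
sharp Hardy--Littlewood--Sobolev inequality}, Oper. Theory Adv. Appl. \textbf{219}
(2012), 55--67.

\bibitem{Grinberg} E.~L. Grinberg, \emph{Isoperimetric inequalities and identities for
$k$-dimensional cross-sections of convex bodies}, Math. Ann. \textbf{291} (1991), 75--86.

\bibitem{Hersch} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes
sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem{KR} M.~Kiderlen and J.~Rataj, \emph{Dilation volumes of sets of finite
perimeter}, Adv. in Appl. Probab. \textbf{50} (2018), 1095--1118.

\bibitem{LW} L.~H. Loomis and H.~Whitney, \emph{An inequality related to the
isoperimetric inequality}, Bull. Amer. Math. Soc. \textbf{55} (1949), 961--962.

\bibitem{Lutwak1} E.~Lutwak, \emph{A general isepiphanic inequality}, Proc. Amer. Math.
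Soc. \textbf{90} (1984), 415--421.

\bibitem{Lutwak2} E.~Lutwak, \emph{Inequalities for Hadwiger's harmonic
quermassintegrals}, Math. Ann. \textbf{280} (1988), 165--175.

\bibitem{Maggi} F.~Maggi, \emph{Sets of finite perimeter and geometric variational
problems}, Cambridge University Press, 2012.

\bibitem{Milman} E.~Milman, \emph{A sharp centro-affine isospectral inequality of
Szeg\H{o}--Weinberger type and the $L^p$-Minkowski problem}, J. Differential Geom.
\textbf{127} (2024), 373--408.

\bibitem{MY} E.~Milman and A.~Yehudayoff, \emph{Sharp isoperimetric inequalities for
affine quermassintegrals}, J. Amer. Math. Soc. \textbf{36} (2023), 1061--1101;
arXiv:2005.04769.

\bibitem{MP} B.~Morris and Y.~Peres, \emph{Evolving sets, mixing and heat kernel
bounds}, Probab. Theory Related Fields \textbf{133} (2005), 245--266.

\bibitem{PP} G.~Paouris and P.~Pivovarov, \emph{Small-ball probabilities for the volume
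of random convex sets}, Discrete Comput. Geom. \textbf{49} (2013), 601--646.

\bibitem{Petty} C.~M. Petty, \emph{Surface area of a convex body under affine
transformations}, Proc. Amer. Math. Soc. \textbf{12} (1961), 824--828.

\bibitem{Schneider} R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory},
2nd ed., Cambridge University Press, 2014.

\bibitem{Slepian} D.~Slepian, \emph{The one-sided barrier problem for Gaussian noise},
Bell System Tech. J. \textbf{41} (1962), 463--501.

\bibitem{Zhang} G.~Zhang, \emph{The affine Sobolev inequality}, J. Differential Geom.
\textbf{53} (1999), 183--202.

\end{thebibliography}

\end{document}
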